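\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\mathbf e}
\newcommand{\rh}{\mathrm h}
\newcommand{\rc}{\mathrm c}
\newcommand{\rp}{\mathrm p}
\DeclareMathOperator{\supp}{supp}

\title{Instability of the vacuum for the Vlasov--Poisson system\\ in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vacuum is nonlinearly unstable for the repulsive Vlasov--Poisson system in $\R^3$ with a uniform magnetic field. We construct smooth, compactly supported data that tend to zero in the Schwartz class and whose macroscopic densities become arbitrarily large in $C^{17}$. The decay estimates of the free flow already fail for the first derivative of the density. The small data theory initiated by Bardos and Degond therefore does not extend to the magnetized system. We also show that the decay estimates fail for generic smooth data, however small.
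\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of small solutions of
\begin{equation}\label{VP}
\left\{
\begin{aligned}
&\partial_t f+v\cdot\nabla_x f+(E+v\wedge B)\cdot\nabla_v f=0,\\
&E=K*\rho,\qquad K(x)=\frac{x}{4\pi|x|^3},\qquad \rho(t,x)=\int_{\R^3}f(t,x,v)\,dv,\\
&f(0,\cdot)=f^{in}\ge 0 .
\end{aligned}
\right.
\end{equation}
The unknown $f$ is the phase space density of a single species of charged particles in $\R^3$. They repel each other and move in the constant field $B=(0,0,\omega)$, with $\omega>0$.

When $B=0$, smooth solutions are global \cite{LP,Pf,Sc}, and the small ones are well understood. Bardos and Degond \cite{BD} proved that their density decays like $t^{-3}$, as under free transport. Each derivative gains a factor $t^{-1}$ \cite{HRV,Sm}, and the solutions scatter after a logarithmic correction of the trajectories \cite{CK,IPWW}.

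When $B\neq0$, global regularity is due to Rege \cite{R1}; see \cite{R2,BGIJ} for variable fields. These results do not describe the solution as $t\to\infty$. Long time behavior has been studied for the linearization at homogeneous equilibria \cite{BW,CDRW}. Near the vacuum, the linearized flow disperses only in the direction of $B$, and it satisfies
\begin{equation}\label{free}
\norm{\partial_3^j\rho(t)}_\infty\le C_j(1+t)^{-1-j}\norm{f^{in}}_{N_j},\qquad j\ge0,
\end{equation}
where $\norm{\cdot}_N$ is a Schwartz norm. Whether small solutions of \eqref{VP} satisfy \eqref{free} is the magnetized form of the problem solved by Bardos and Degond, and to our knowledge it has remained open. The closest results we know concern the screened system on the line, which has the same rate of dispersion. They are stability theorems, valid over long times for analytic data \cite{IRW} and for all times for Gevrey data \cite{Wei}.

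We show that the answer is negative. A cloud of mass $\varepsilon$ spreads into a column of density $\varepsilon/t$, so it goes through about $\sqrt{\varepsilon t}$ plasma oscillations before time $t$. This number is unbounded, whereas it stays small when $B=0$. Two clouds that start at different heights eventually overlap with a relative velocity of order $1/t$, and they then undergo the two-stream instability \cite{BG} at very short wavelengths.

Our main tool is the representation formula for $\rho$ along the magnetized characteristics, which Rege \cite{R1} derived by extending the method of Lions and Perthame \cite{LP}. Its kernel is periodic across $B$ and grows linearly along $B$. In \cite{R1} it is used on intervals shorter than a cyclotron period. We use it over many periods, where the parallel entry dominates. It then yields a bound on the growth rate of all perturbations, and two cold streams attain that bound. The other difficulty is to trigger the instability at a prescribed late time. We keep the column smooth up to that time, and then send across it a tiny cloud on a very wide helix.

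The passage from a sharp linear bound to nonlinear instability follows the scheme of Guo and Strauss \cite{GS}. Two-stream instabilities at small scales were used in the quasineutral limit by Han-Kwan and Hauray \cite{HH}. The shrinking radius in the appendix comes from the abstract Cauchy--Kovalevskaya theorem \cite{Ni}, and Baire's theorem is used as in Hani \cite{Ha}.

We state the results in Section~\ref{s:res} and collect four lemmas in Section~\ref{s:prel}. Section~\ref{s:main} contains the proof of the instability, and Section~\ref{s:add} treats generic data. An estimate on derivatives of high order is postponed to the appendix.

\section{Results}\label{s:res}

We write $z=(x,v)$, $x_\perp=(x_1,x_2)$, $\e=(0,0,1)$, $\jt=1+t$, and
\[
\norm{f}_N=\max_{|\alpha|\le N}\sup_z\,(1+|z|)^N|\partial^\alpha f(z)|.
\]
Let $\mathcal S_+$ be the set of nonnegative Schwartz functions on $\R^6$. Let $\mathcal X_+$ be the larger set of nonnegative smooth functions such that $(1+|v|)^N\partial^\alpha f\in L^1(\R^6)$ for all $N$ and $\alpha$. Each is a closed subset of a Fr\'echet space, and in each the compactly supported functions are dense.

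\begin{definition}
A solution of \eqref{VP} is a bounded, nonnegative distributional solution that is weakly continuous in time and satisfies $\rho\in L^\infty_{loc}([0,\infty);L^1\cap L^\infty)$.
\end{definition}

Every $f^{in}\in\mathcal X_+$ gives rise to exactly one solution, which is $C^1$ and constant along characteristics. This follows from the regularity and uniqueness theorems of \cite[Section~2]{R1}, the second of which extends \cite{Lo}. If $f^{in}\in C_c^\infty$, the usual Schauder bootstrap shows that the solution is smooth, and it has compact support at each time.

\subsection{Main result}

\begin{theorem}[Instability of the vacuum]\label{t:main}
Let $\omega>0$. There are nonnegative data $f_k^{in}\in C_c^\infty(\R^6)$ and times $t_k\sim2\pi k^6/\omega$ such that, for all $N\ge0$ and $j\ge1$ and all sufficiently large integers $k$,
\begin{equation}\label{mainest}
\norm{f_k^{in}}_N\le k^{-4}(\log k)^{C_N},\qquad
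\norm{\partial_3^j\rho_k(t_k)}_\infty\ge c_j\,k^{j-16},
\end{equation}
with $c_j>0$. In particular $f_k^{in}\to0$ in the Schwartz class, while $\norm{\partial_3^{17}\rho_k(t_k)}_\infty\to\infty$.
\end{theorem}

\begin{remark}
Taking $j=1$ gives $t_k^2\norm{\partial_3\rho_k(t_k)}_\infty/\norm{f_k^{in}}_N\to\infty$ for every $N$. Thus \eqref{free} fails at the first derivative, in every neighborhood of zero and for every choice of the norm.
\end{remark}

\begin{remark}
The exponents are not optimized. The supports of the $f_k^{in}$ are not contained in a fixed ball. We do not decide whether the vacuum is stable under perturbations with a fixed support, or in an analytic or Gevrey topology.
\end{remark}

\subsection{Additional results}

The solutions of Theorem~\ref{t:main} are each large at one time. The next two results concern a single solution as $t\to\infty$. We say that a solution has property (G) if
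\[
\sup_{t\ge0}\norm{\rho(t)}_\infty=\infty,
\qquad\text{or}\qquad
\limsup_{t\to\infty}\ t^{(17-j)/6}\norm{\partial_3^j\rho(t)}_\infty=\infty\ \text{ for every }j\ge2 .
\]
Property (G) is incompatible with \eqref{free}, and it implies $\limsup_{t\to\infty}\norm{\rho(t)}_{C^{17}}=\infty$.

\begin{theorem}[Generic growth]\label{t:X}
For all data in a dense $G_\delta$ subset of $\mathcal X_+$, the solution has property {\rm(G)}.
\end{theorem}

\begin{theorem}[Localized data]\label{t:S}
For all data in a dense $G_\delta$ subset of $\mathcal S_+$, the solution has property {\rm(G)} or satisfies $\int_0^\infty\norm{E_3(t)}_\infty dt=\infty$.
\end{theorem}

The free flow satisfies neither alternative, since there $E_3=O(t^{-2}\log t)$.

\section{Preliminaries}\label{s:prel}

Replacing $f$ by $\omega f(t/\omega,x,\omega v)$, we assume from now on that $\omega=1$. The free magnetized flow is the linear, volume preserving map $\Phi_t(x,v)=(x+S_tv,R_tv)$, where
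\[
S_t=\begin{pmatrix}\sin t&1-\cos t&0\\ \cos t-1&\sin t&0\\0&0&t\end{pmatrix},
\qquad R_t=\frac{d}{dt}S_t .
\]
We put $X_tz=x+S_tv$ and call $g(t)=f(t)\circ\Phi_t$ the \emph{profile} of $f$. For $t>0$ the density is
\begin{equation}\label{dens}
\rho(t,x)=\frac1t\int_{\R}\int_{\R^2}g\Big(t;\ x_\perp-S_tw,\ y;\ w,\ \frac{x_3-y}{t}\Big)\,dw\,dy .
\end{equation}
Suppose that $f$ is transported by the force $-\nabla\phi+v\wedge B$, and let $H(t,z)=\phi(t,X_tz)$. Since $S_{-t}=-S_t^T$ and $R_tv=v+(S_tv)\wedge B$, the profile solves
\begin{equation}\label{prof}
\partial_tg+b\cdot\nabla g=0,\qquad b=\Phi_{-t}(0,-\nabla\phi)=\big(\nabla_vH,\ -\nabla_xH+\nabla_vH\wedge B\big).
\end{equation}
Thus $b=\mathcal J\nabla H$ for a constant matrix $\mathcal J$. If $\phi$ is the Coulomb potential of $f$, then $H=\Gamma_t*g$, where $\Gamma_t(z)=(4\pi|X_tz|)^{-1}$ and the convolution is on $\R^6$.

Let $\B$ be the closed ball of radius $10$ centered at the origin of $\R^6$. Put
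\[
\Omega_t=X_t\B,\qquad \kappa(t)=\log(2+t)/\jt .
\]

\begin{lemma}\label{l:disp}
Let $g$ be supported in a translate of $\B$. The density of $g\circ\Phi_{-t}$ is supported in a vertical cylinder of radius $C$ and length $C\jt$, and
\[
\norm{\rho}_\infty+\norm{K*\rho}_\infty\le\frac{C\norm g_\infty}{\jt},\qquad
\norm{\Gamma_t*g}_\infty\le C\kappa(t)\norm g_\infty,\qquad
\norm{\nabla\Gamma_t*g}_\infty\le C\norm g_\infty .
\]
\end{lemma}
\begin{proof}
The support property is clear. The bound on $\rho$ is clear for $t\le1$ and follows from \eqref{dens} for $t\geq1$. Over the cylinder, the integral of $|x-x'|^{-2}$ is $O(1)$ and that of $|x-x'|^{-1}$ is $O(\log(2+t))$. Finally $|\nabla H|\le C\jt|\nabla\phi|$.
\end{proof}

The next lemma is the representation formula of \cite{LP,R1}, written around a reference flow. When $E^0=0$ one has $J=S_{t-t'}$, which is the kernel of \cite{R1}.

\begin{lemma}[Representation formula]\label{l:rep}
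Let $f^0,f^1$ be smooth in $z$, compactly supported, equal at time $t_0$, and transported by the forces $E^0+v\wedge B$ and $E^0+u+v\wedge B$. The fields are smooth in $x$ and piecewise continuous in $t$. Let $X^0(t;t',z)$ be the position at time $t$ of the characteristic of $f^0$ that passes through $z$ at time $t'$, and let $J=\partial_vX^0$. Then $\tilde E=K*(\rho^1-\rho^0)$ satisfies, for every gradient field $w\in L^2(\R^3)$,
\begin{equation}\label{rep}
\langle\tilde E(t),w\rangle=-\int_{t_0}^t\!\int f^1(t',z)\,w\big(X^0(t;t',z)\big)\cdot J(t;t',z)\,u(t',x)\,dz\,dt' .
\end{equation}
\end{lemma}
\begin{proof}
The difference $f^1-f^0$ solves the equation of $f^0$ with the source $-\mathrm{div}_v(uf^1)$. Test it against $\psi(X^0(t;t',z))$, where $\psi\in C_c^\infty$, and integrate by parts in $v$. As $\langle\tilde E,\nabla\psi\rangle=-\int(\rho^1-\rho^0)\psi$, this is \eqref{rep} for $w=\nabla\psi$. Both sides are continuous in $w\in L^2$.
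\end{proof}

The last two lemmas give an upper and a lower bound with the same rate
\[
\gamma_0=1/\sqrt8 .
\]
This is the classical maximal growth rate of two equal cold streams.

\begin{lemma}\label{l:pos}
If $\psi\in L^2(0,s_1)$ takes values in a real Hilbert space and $\gamma>0$, then
\[
-\int_0^{s_1}e^{-2\gamma s}\Big\langle\psi(s),\int_0^s(s-s')\psi(s')\,ds'\Big\rangle ds\le\frac1{8\gamma^2}\int_0^{s_1}e^{-2\gamma s}\norm{\psi(s)}^2ds .
\]
\end{lemma}
\begin{proof}
Extend $e^{-\gamma s}\psi$ by zero and use Plancherel's theorem. The multiplier is
\[
-\mathrm{Re}\,(\gamma+i\theta)^{-2}=\frac{\theta^2-\gamma^2}{(\theta^2+\gamma^2)^2}\le\frac1{8\gamma^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:volt}
Let $\nu=\sqrt{3/8}$, and let $*$ denote convolution on $[0,\infty)$. If $q=-(s\cos\nu s)*(q+q_F)+r$, then $q=r+\Lambda*(q_F+r)$, where
\[
\Lambda(s)=\gamma_0\sinh(\gamma_0s)-\tfrac98\sqrt{\tfrac8{15}}\,\sin\Big(\sqrt{\tfrac{15}8}\,s\Big).
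\]
\end{lemma}
\begin{proof}
The Laplace transform of $s\cos\nu s$ is $\mathcal K=(\lambda^2-\nu^2)/(\lambda^2+\nu^2)^2$, and
\[
-\frac{\mathcal K}{1+\mathcal K}=\frac{1/8}{\lambda^2-1/8}-\frac{9/8}{\lambda^2+15/8}.\qedhere
\]
\end{proof}

We will also use the inequalities
\begin{equation}\label{interp}
\norm{K*\rho}_\infty\le C\norm\rho_1^{1/3}\norm\rho_\infty^{2/3},\qquad
\norm{K*\rho}_\infty\le C\norm{K*\rho}_2^{2/5}\norm\rho_\infty^{3/5}.
\end{equation}
The first is standard. For the second, take a radial mollifier $\theta_r$ at scale $r$. Then $\norm{K-K*\theta_r}_1\le Cr$ and $\norm{\theta_r}_2\le Cr^{-3/2}$, and one optimizes in $r$.

\section{Proof of the instability}\label{s:main}

\subsection{The initial data}

Let $k$ be a large integer and $\ell=\log k$. We set
\begin{gather*}
T=2\pi k^6,\qquad \varpi=k^{-5},\qquad \varepsilon=\varpi^2T=2\pi k^{-4},\qquad \eta=\nu\varpi T^2\approx k^7,\\
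\sigma=\ell^{-10},\qquad U=\sigma^{-2},\qquad a=e^{-\ell^2},\qquad V=k^{100},\qquad W=k^{70}.
\end{gather*}
The instability is triggered at time $T$, which is a multiple of the cyclotron period. At that time the plasma frequency is $\varpi$, and the unstable wave number is $\eta/T\approx k$. We also put
\[
\beta=\frac a{\eta V},\qquad A=\varpi\beta T^{1/2},\qquad t_0=T-1,\qquad t_k=t_0+\frac L\varpi,
\]
where $L$ is defined by
\begin{equation}\label{defL}
Ae^{\gamma_0L}=k^{-14}.
\end{equation}
Thus $L\approx\ell^2$ and $t_k/T=1+O(L/k)$.

Fix nonnegative functions $\zeta,\mu,\chi$ on $\R^3$ and $G$ on $\R^6$, whose derivatives of order $i$ are bounded by $C^{i+1}(i!)^2$, such that:
\begin{itemize}
\item $\zeta\le1$, $\zeta=1$ on $B(0,2)$, and $\supp\zeta\subset B(0,3)$;
\item $\chi=1$ on $B(0,1/2)$ and $\supp\chi\subset B(0,1)$;
\item $\mu$ and $G$ have integral one and are supported in $B(0,1/4)$.
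\end{itemize}
The \emph{column} and the \emph{projectile} have the initial data
\begin{align*}
f_\rc^{in}(z)&=\frac{\varepsilon}{2\sigma^3}\,\zeta(x_\perp,v_3)\sum_\pm\mu\Big(\frac{x_3\mp1}\sigma,\frac{v_\perp}\sigma\Big),\\
f_\rp^{in}(z)&=a\,G(z-z_*)\Big(1+\cos\frac{\eta(x_3+Tv_3)}{T}\Big),\qquad z_*=\big((0,0,-TW),(V,0,W)\big).
\end{align*}
The center of the projectile follows the helix
\[
X_tz_*=\big(V\sin t,\ V(\cos t-1),\ W(t-T)\big),
\]
which crosses the column only near $t=T$. Since $a$ is smaller than every power of $1/k$, we have for large $k$
\begin{equation}\label{small}
\norm{f_\rc^{in}+f_\rp^{in}}_N\le k^{-4}\ell^{C_N}.
\end{equation}

For Section~\ref{s:add} we allow a third component, the \emph{host}. It is any nonnegative $f_\rh^{in}\in C_c^\infty$, and it is zero in Theorem~\ref{t:main}. The solution with data $f_\rh^{in}+f_\rc^{in}+f_\rp^{in}$ splits as $f_\rh+f_\rc+f_\rp$, all three parts being transported by the total field $E$.

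\begin{proposition}\label{p:key}
Let $M\ge1$, let the host have mass at most $M$, and let $t_1\le t_k$. Assume that, for $0\le t\le t_1$,
\begin{equation}\label{H}
\norm{E(t)}_\infty\le M,\qquad \supp\rho_\rh(t)\subset\{-2k^{13}\le x_3\le-U\jt/2\}.
\end{equation}
If $k$ is large enough in terms of $M$, then $\norm{K*(\rho_\rc+\rho_\rp)}_\infty\le k^{-3}$ on $[0,t_1]$. If moreover $t_1=t_k$, then for each $j\ge1$ and for $k$ large enough in terms of $M$ and $j$,
\[
\norm{\partial_3^j\rho(t_k)}_\infty\ge c(M,j)\,k^{j-16}.
\]
\end{proposition}

We now prove this proposition. All times lie in $[0,t_1]$, and the constants implicit in $\lesssim$ do not depend on $k$ or $t_1$.

\subsection{The field of the projectile}

Let $E_{fl}$ be the Coulomb field of the freely moving, unmodulated cloud $aG(\Phi_{-t}z-z_*)$. We define the forcing $F$ and a test function $\Theta$ by
\[
F=\mathbf 1_{|t-T|\le1}\,(K*\rho_\rp-E_{fl}),\qquad
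\Theta(t,x)=-\frac t\eta\,\chi\Big(x_\perp,\frac{x_3}t\Big)\cos\frac{\eta x_3}t .
\]
For $t\in[t_0,t_k]$, the function $\Theta$ is supported in $\Omega_t$, we have $|\Omega_t|\lesssim T$, and
\begin{equation}\label{gradT}
\nabla\Theta=\chi(x_\perp,x_3/t)\sin(\eta x_3/t)\,\e+O(1/k).
\end{equation}

\begin{lemma}\label{l:proj}
The profile of $f_\rp$ is supported in $z_*+\B$, and
\begin{equation}\label{Fup}
\int\sup_{\Omega_t}|F(t)|\,dt\lesssim\beta .
\end{equation}
If $t_1\ge T+1$, then also
\begin{equation}\label{Flow}
\int\langle F(t),\nabla\Theta(t)\rangle\,dt\gtrsim\beta T .
\end{equation}
\end{lemma}

\begin{proof}
\emph{First step: the projectile is almost free.} Since $|E|\le M$, the particles of the projectile stay within $O(k^{12})$ of $X_tz_*$, and their velocities stay in a ball of radius $O(T)$. By \eqref{interp}, their own field is $O(aT^2)$. All other particles lie in $|x_3|\le2k^{13}$. When $|t-T|\ge k^{-56}$, these are at distance at least $W|t-T|/2$ from the projectile. So along any characteristic of the projectile
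\[
\int|E|\,dt\lesssim k^{-56}+k^{56}W^{-2}+aT^3\lesssim k^{-56}.
\]
Its position therefore differs from the free one by $O(k^{-50})$, and its profile coordinate moves by $O(k^{-50})$. This proves the first claim.

\emph{Second step: the upper bound.} Let $|t-T|\le1$. Write $F=F_0+F_1$, where $F_0$ is the field of the freely transported oscillating part of $f_\rp^{in}$, and $F_1$ accounts for the deflection. Let $d=|x_\perp-(X_tz_*)_\perp|$. We have
\[
|K(p)-K(p')|\lesssim|p-p'|^{1/2}\big(|p|^{-5/2}+|p'|^{-5/2}\big).
\]
With the first step and Lemma~\ref{l:disp}, this gives
\begin{equation}\label{F1}
|F_1|\lesssim a\,k^{-25}(1+d)^{-2}.
\end{equation}

By \eqref{dens}, the density that generates $F_0$ has the form $\frac at\,\mathrm{Re}\big(e^{i\eta x_3/t}m_t(x)\big)$. Here $m_t$ is supported in a cylinder of radius $O(1)$ and length $O(T)$ around $X_tz_*$, and $|\partial_3^im_t|\lesssim T^{-i}$ for $i\le2$. Let $r=|x_\perp-x'_\perp|$. Estimating directly, or after two integrations by parts, we get
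\[
\Big|\int K(x-x')e^{i\eta x_3'/t}m_t(x')\,dx_3'\Big|\lesssim\min\big(r^{-1},\ k^{-2}(r^{-3}+r^{-2})\big).
\]
Integration over a disc in $x'_\perp$ gives $O(k^{-1}(1+d)^{-2})$. Hence $|F_0|\lesssim(a/\eta)(1+d)^{-2}$. On $\Omega_t$ we have $1+d\gtrsim1+V|t-T|$, and \eqref{Fup} follows.

\emph{Third step: the lower bound.} By \eqref{F1}, the contribution of $F_1$ to \eqref{Flow} is $O(k^{-18}\beta T)$. Integrating by parts, we have
\[
\langle F_0,\nabla\Theta\rangle=\frac{at}\eta\int G(z-z_*)\,\chi\Big((X_tz)_\perp,v_3+\frac{x_3}t\Big)\cos\Big(\eta v_3+\frac{\eta x_3}T\Big)\cos\Big(\eta v_3+\frac{\eta x_3}t\Big)dz .
\]
This vanishes unless $|t-T|\lesssim1/V$. In that case the two phases differ by $O(kW/V)=o(1)$, so the product of the cosines is the square of the first one, up to $o(1)$. For $|t-T|\le1/(10V)$ the factor $\chi$ equals one on the support of the integrand. The integral of $G(z-z_*)\cos^2(\eta v_3+\eta x_3/T)$ tends to $1/2$. Integration in time now gives the lower bound $c\,aT/(\eta V)=c\beta T$.
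\end{proof}

\subsection{The reference solution}

Let $f^0$ be the solution with data $f_\rc^{in}$ that is transported by its own Coulomb field and by the given external field
\[
E_{ext}=K*\rho_\rh+K*\rho_\rp-F .
\]
The column feels the external field $E_{ext}+F$. In particular $f^0=f_\rc$ up to time $t_0$. Write $E_{ext}=-\nabla\phi_{ext}$ and $H_{ext}=\phi_{ext}\circ X_t$. We claim that
\begin{equation}\label{ext}
\sup_\B|\partial^\alpha H_{ext}(t)|\le C^{|\alpha|}(|\alpha|!)^2\,\sigma^4\kappa(t),\qquad|\alpha|\ge1 .
\end{equation}
The host is at distance at least $U\jt/4$ from $\Omega_t$, and so is the projectile when $|t-T|>1$. The derivatives of order $i$ of $1/|x|$ are bounded by $C^ii!\,|x|^{-1-i}$. These two sources therefore contribute at most $C^{|\alpha|}|\alpha|!\,U^{-2}\jt^{-1}$, and $U^{-2}=\sigma^4$. When $|t-T|\le1$, the projectile is replaced by the source of $E_{fl}$, to which we apply Lemma~\ref{l:disp} with $g=a\,\partial^\alpha G(\cdot-z_*)$. This proves \eqref{ext}.

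Let $g^0$ be the profile of $f^0$, let $E^0=K*\rho^0+E_{ext}$, and let $H^0=\Gamma_t*g^0+H_{ext}$. The following statement is proved in the appendix.

\begin{proposition}\label{p:ref}
The solution $f^0$ exists on $[0,t_1]$ and satisfies
\begin{gather*}
\supp g^0\subset\{|z|\le4,\ |v_\perp|\le2\sigma,\ \big||x_3|-1\big|\le2\sigma\},\\
\norm{g^0-f_\rc^{in}}_\infty\lesssim\varepsilon\ell^2,\qquad
\norm{\nabla g^0}_\infty\lesssim\varepsilon\sigma^{-4},\qquad
\sup_\B\big(|\nabla H^0|+|\nabla^2H^0|\big)\lesssim\sigma^4\kappa(t).
\end{gather*}
\end{proposition}

If $t_1\le t_0$, Proposition~\ref{p:key} now follows from Lemma~\ref{l:disp}. So we assume $t_1>t_0$, and from here on we consider only times $t\ge t_0$.

We insert Proposition~\ref{p:ref} into \eqref{dens}. Since $\varepsilon/t=\varpi^2(1+O(L/k))$, we obtain
\begin{equation}\label{rho0}
\rho^0\le(1+C\sigma)\varpi^2,\qquad|\partial_3\rho^0|\lesssim\varepsilon\sigma^{-4}T^{-2},
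\end{equation}
and
\begin{equation}\label{halves}
\int_{\pm(x_3-tv_3)>0}f^0\,dv=\tfrac12\big(1+O(\sigma)\big)\varpi^2\qquad\text{if }|(x_\perp,x_3/t)|\le1 .
\end{equation}

Consider a characteristic of $f^0$ whose profile coordinate has norm at most $5$ at a time $t'$. By \eqref{prof}, this coordinate stays in $\B$. We have $\nabla_xH=\nabla\phi$ and $\partial_{v_3}H=t\,\partial_3\phi$, so along the characteristic
\[
|E^0_\perp|+|\nabla E^0_\perp|\lesssim\ell/T,\qquad|E^0_3|+|\nabla E^0_3|\lesssim\ell/T^2 .
\]
Now use the integral equations
\[
X^0=x+S_{t-t'}v+\int_{t'}^tS_{t-t''}E^0\,dt'',\qquad
J=S_{t-t'}+\int_{t'}^tS_{t-t''}\nabla E^0\,J\,dt'' .
\]
Here $t-t'\le L/\varpi\lesssim k^5\ell^2$ and $|S_{t-t''}\nabla E^0|\lesssim\ell/T$. The transverse block of $S$ is bounded. It follows that
\begin{equation}\label{char}
\begin{gathered}
|(X^0-x-S_{t-t'}v)_\perp|\lesssim\frac{\ell^3}k,\qquad|X^0_3-x_3-(t-t')v_3|\lesssim\frac{\ell^5}{k^2},\\
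|J-(t-t')\,\e\otimes\e|\lesssim\frac{\ell^5}{k\varpi}.
\end{gathered}
\end{equation}

\subsection{Control of the electric field}

We use the rescaled time $s=\varpi(t-t_0)\in[0,L]$, and $s'$ corresponds to $t'$ in the same way. We apply Lemma~\ref{l:rep} with
\[
f^1=f_\rc,\qquad\tilde E=K*(\rho_\rc-\rho^0),\qquad u=\tilde E+F .
\]
Let $[0,s_1]$ be the largest interval, within $t\le t_1$, on which
\begin{equation}\label{boot}
\norm{f_\rc-f^0}_\infty\le k^{-5}\quad\text{and the profile of $f_\rc$ is supported in }|z|\le5 .
\end{equation}
Let $Y(s,z)=X^0(t;t_0,z)$ and $d\mathfrak m=\varpi^{-2}f^0(t_0,z)\,dz$. By \eqref{rho0}, the image of $\mathfrak m$ under $Y(s,\cdot)$ has density at most $1+C\sigma$. We write $\norm\cdot_\Omega$ for the norm of $L^2(\Omega_t)$. Then \eqref{Fup} gives
\begin{equation}\label{FA}
\int\norm{F(s)}_\Omega\,ds\lesssim A .
\end{equation}

\begin{lemma}\label{l:win}
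For $s\le s_1$ and every gradient field $w\in L^2$,
\begin{equation}\label{win}
\begin{aligned}
\langle\tilde E(s),w\rangle={}&-\int_0^s(s-s')\int w_3\big(Y(s)\big)\,u_3\big(s',Y(s')\big)\,d\mathfrak m\,ds'\\
&+O\Big(k^{-1/2}\norm w_2\int_0^s\norm{u(s')}_\Omega\,ds'\Big).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
The main term is obtained from \eqref{rep} by replacing $f^1$ by $f^0$ and $J$ by $(t-t')\e\otimes\e$. We estimate the two errors with the Cauchy--Schwarz inequality in $z$.

The measure $|f_\rc-f^0|(t')\,dz$ has spatial density $O(k^{-5}/T)=O(\varpi^2/k)$, by \eqref{boot} and Lemma~\ref{l:disp}. The same holds after transport to time $t$ by the reference flow, which preserves volume and keeps the profile in $\B$. Since $|J|\lesssim L/\varpi$ and $dt'=ds'/\varpi$, the first replacement produces the factor $O(L/k)$. By \eqref{rho0} and \eqref{char}, the second produces the factor $O(\ell^5/k)$.
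\end{proof}

\begin{proposition}\label{p:up}
The bounds \eqref{boot} hold up to time $t_1$, and
\begin{equation}\label{up}
\norm{\tilde E(s)}_2\lesssim\int_0^s(1+s-s')\norm{u(s')}_\Omega\,ds'\lesssim LAe^{\gamma_0s}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\gamma=\gamma_0+1/L$ and $I^2=\int_0^{s_1}e^{-2\gamma s}\norm{\tilde E(s)}_2^2\,ds$. Take $w=\tilde E(s)$ in \eqref{win}, multiply by $e^{-2\gamma s}$ and integrate. Apply Lemma~\ref{l:pos} to $\psi(s)=\tilde E_3(s,Y(s))\in L^2(\mathfrak m)$, and use \eqref{FA} for the terms containing $F$. We obtain
\[
I^2\le\Big(\frac{1+C\sigma}{8\gamma^2}+Ck^{-1/2}\Big)I^2+CAI .
\]
Since $\sigma L\to0$, the bracket is at most $1-c/L$. Thus $I\lesssim LA$.

The first inequality in \eqref{up} is a direct consequence of \eqref{win}. The integral there is at most $Ce^{\gamma s}I+C(1+s)A$, and $e^{\gamma s}\le e\cdot e^{\gamma_0s}$. This proves \eqref{up} on $[0,s_1]$.

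It remains to improve \eqref{boot}. We have $\norm{\tilde E}_2\lesssim Lk^{-14}$ by \eqref{defL}, and $\norm{\rho_\rc-\rho^0}_\infty\lesssim k^{-11}$ by \eqref{boot}. So \eqref{interp} gives $\norm{\tilde E}_\infty\lesssim Lk^{-61/5}$. Together with \eqref{Fup}, this yields
\[
\int\sup_{\Omega_t}|u|\,dt\lesssim L^2k^{-36/5}.
\]
Along the characteristics of $f_\rc$, the derivative of $f_\rc-f^0$ is $-u\cdot\nabla_vf^0$. Moreover $|\nabla_vf^0|\lesssim T\norm{\nabla g^0}_\infty\lesssim k^2\sigma^{-4}$. Therefore
\[
\norm{f_\rc-f^0}_\infty\lesssim\sigma^{-4}L^2k^{-26/5}=o(k^{-5}).
\]
The profile coordinates of $f_\rc$ move with speed $O(\sigma^4\kappa+T|u|)$, so they move by $o(1)$ from the ball $|z|\le4$. By continuity, $s_1$ corresponds to $t_1$.
\end{proof}

The profiles of the column and of the projectile are bounded by $C\varepsilon\sigma^{-3}$ and $Ca$, and each is supported in a translate of $\B$. Lemma~\ref{l:disp} now gives the first assertion of Proposition~\ref{p:key}.

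\subsection{Growth of one mode}

From now on $t_1=t_k$. Define
\[
q(s)=\langle\tilde E,\nabla\Theta\rangle=-\int(\rho_\rc-\rho^0)\Theta\,dx,\qquad q_F(s)=\langle F,\nabla\Theta\rangle .
\]

\begin{proposition}\label{p:low}
We have $q(L)\gtrsim k^{-11}$.
\end{proposition}
\begin{proof}
Take $w=\nabla\Theta(t)$ in \eqref{win}, so that $\norm w_2\lesssim T^{1/2}$. The inner integral equals $\int u_3(s',x)Q(x)\,dx$, where
\[
Q(x)=\varpi^{-2}\int f^0(t',x,v)\,\partial_3\Theta\big(t,X^0(t;t',x,v)\big)\,dv .
\]
Let $(x,v)\in\supp f^0(t')$ and $y=x_3-t'v_3$. Then $|v_\perp|\le2\sigma$ and $\big||y|-1\big|\le2\sigma$. By \eqref{char}, we have $X^0_\perp=x_\perp+O(\sigma)$ and
\[
\frac{\eta X_3^0}t=\frac{\eta x_3}{t'}-\frac{\eta y(t-t')}{tt'}+O\Big(\frac{\ell^5}k\Big)
=\frac{\eta x_3}{t'}-\nu(s-s')\,\mathrm{sgn}\,y+O(\sigma L).
\]
In view of \eqref{gradT}, this means that
\[
\partial_3\Theta(t,X^0)=\chi\Big(x_\perp,\frac{x_3}{t'}\Big)\sin\Big(\frac{\eta x_3}{t'}-\nu(s-s')\,\mathrm{sgn}\,y\Big)+O(\sigma L).
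\]
By \eqref{halves}, the two signs of $y$ have equal weights on the support of $\chi$, up to $O(\sigma)$. Averaging over them gives
\[
\big|Q\,\e-\cos(\nu(s-s'))\,\nabla\Theta(t')\big|\lesssim\sigma L\,\mathbf 1_{\Omega_{t'}} .
\]
Hence $q$ satisfies the equation of Lemma~\ref{l:volt}. By \eqref{up}, the remainder obeys
\[
|r(s)|\lesssim\sigma LT^{1/2}\int_0^s(1+s-s')\norm{u(s')}_\Omega\,ds'\lesssim\sigma L^2AT^{1/2}e^{\gamma_0s}.
\]
As $|\Lambda(s)|\lesssim e^{\gamma_0s}$ and $\sigma L^3\to0$, we have $(r+\Lambda*r)(L)=o(AT^{1/2}e^{\gamma_0L})$.

The function $q_F$ is supported in $[0,2\varpi]$. By Lemma~\ref{l:proj},
\[
\int|q_F|\,ds\lesssim AT^{1/2}\lesssim\int q_F\,ds .
\]
For $s'\in[0,2\varpi]$ we have $\Lambda(L-s')=(\gamma_0/2+o(1))e^{\gamma_0L}$. We conclude that
\[
q(L)\gtrsim AT^{1/2}e^{\gamma_0L}\approx k^{-11}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[End of the proof of Proposition~\ref{p:key}]
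At $t=t_k$, let
\[
\Theta_j=-\Big(\frac t\eta\Big)^{j+1}\chi\Big(x_\perp,\frac{x_3}t\Big)\cos\Big(\frac{\eta x_3}t-\frac{j\pi}2\Big).
\]
Then $\norm{\Theta_j}_1\lesssim_jk^{5-j}$ and $\norm{\Theta-\partial_3^j\Theta_j}_1\lesssim_jk^{-2}$. The host and the projectile vanish on $\Omega_{t_k}$, so $\rho=\rho_\rc$ there. Both $\rho_\rc$ and $\rho^0$ are $O(\varepsilon\sigma^{-3}/T)=O(k^{-10}\sigma^{-3})$. Integrating by parts $j$ times for $\rho_\rc$, and once for $\rho^0$ with \eqref{rho0}, we find
\[
\Big|\int\rho_\rc\Theta\Big|\lesssim_jk^{5-j}\norm{\partial_3^j\rho}_\infty+k^{-12}\sigma^{-3},\qquad
\Big|\int\rho^0\Theta\Big|\lesssim k^{-12}\sigma^{-4}.
\]
Proposition~\ref{p:low} then gives $\norm{\partial_3^j\rho(t_k)}_\infty\gtrsim_jk^{j-16}$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $f_k^{in}=f_\rc^{in}+f_\rp^{in}$, no host, and $M=1$. The first bound in \eqref{mainest} is \eqref{small}. Initially $\norm E_\infty<1$. By Proposition~\ref{p:key}, we have $\norm E_\infty\le k^{-3}$ on every interval $[0,t_1]\subset[0,t_k]$ on which $\norm E_\infty\le1$. By continuity, \eqref{H} holds with $t_1=t_k$, and the second bound follows.
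\end{proof}

\section{Proof of the additional results}\label{s:add}

We prove Theorems~\ref{t:X} and~\ref{t:S} together. For integers $M\ge1$ and $j\ge2$, let $\mathcal F_{M,j}$ be the set of data, in $\mathcal X_+$ or in $\mathcal S_+$, such that
\[
\norm{\rho(t)}_1+\norm{\rho(t)}_\infty\le M\ \ (t\ge0),\qquad
t^{(17-j)/6}\norm{\partial_3^j\rho(t)}_\infty\le M\ \ (t\ge M).
\]
In the case of $\mathcal S_+$ we also require $\int_0^\infty\norm{E_3}_\infty dt\le M$. Every datum for which the conclusion fails lies in one of these sets. By Baire's theorem, it suffices to show that each of them is closed and has empty interior. Note that $\norm E_\infty\le CM$ for data in $\mathcal F_{M,j}$, by \eqref{interp}.

\subsection{The sets are closed}

Let $f_n^{in}\in\mathcal F_{M,j}$ converge to $f^{in}$. The fields are uniformly bounded. So the $f_n(t)$ are bounded and tight, locally uniformly in $t$, and they are equicontinuous in time as distributions. Along a subsequence, $f_n(t)\rightharpoonup f(t)$ in $L^1$ for every $t$. Since $\rho_n$ is bounded in $L^1\cap L^\infty$, we have $E_n(t)\to E(t)$ locally uniformly. Thus $f$ is a solution with data $f^{in}$ and bounded density, and by uniqueness it is the only one. The defining inequalities pass to the limit by weak lower semicontinuity and Fatou's lemma.

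\subsection{The sets have empty interior}

Suppose not. Then $\mathcal F_{M,j}$ has an interior point $f_*\in C_c^\infty$. Let $p_k=f_\rc^{in}+f_\rp^{in}$.

In $\mathcal X_+$, consider $f_*+p_k(x-k^{13}\e,v)$. The seminorms of this space are invariant under translations in $x$. So these data converge to $f_*$, and they belong to $\mathcal F_{M,j}$ for large $k$. After a translation we are in the setting of Section~\ref{s:main}, with the host $f_*(x+k^{13}\e,v)$. The field is bounded by $CM$, so the host moves by $O(k^{12})$ before time $t_k$. Hence \eqref{H} holds, with $CM$ in place of $M$.

In $\mathcal S_+$, consider $f_*+p_k(x-U\e,v-U\e)$. As $U$ is a power of $\log k$, \eqref{small} shows that these data converge to $f_*$. System \eqref{VP} is invariant under Galilean transformations along $\e$. We are therefore again in the setting of Section~\ref{s:main}, with the host $f_*(x+U\e,v+U\e)$. The bound on $\int\norm{E_3}_\infty dt$ gives $|x_3+U\jt|\le C\jt$ on the support of the host, and \eqref{H} holds.

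In both cases Proposition~\ref{p:key} yields
\[
t_k^{(17-j)/6}\norm{\partial_3^j\rho(t_k)}_\infty\ge c\,k ,
\]
with $c>0$ independent of $k$. For large $k$ this contradicts membership in $\mathcal F_{M,j}$. \qed

\section{Appendix}

We prove Proposition~\ref{p:ref}. The equation for the profile loses a derivative on the relevant time scale. We compensate for this with an analytic norm, truncated at the order $n=k^3$.

The external field is smooth in $x$ and piecewise continuous in $t$. So $f^0$ exists and is smooth as long as its support stays bounded, by the standard continuation argument (see \cite[Section~5.1]{R1}). It is enough to prove a priori bounds. We write $g=g^0$ and $b=b_s+b_e$, where
\[
b_s=\mathcal J\nabla\Gamma_t*g,\qquad b_e=\mathcal J\nabla H_{ext}.
\]
All supremum norms are taken over $\B$. For $\lambda>0$ define
\[
\mathcal N=\sum_{i=1}^6\sum_{|\alpha|\le n}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha\partial_ig}_\infty,\qquad
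\mathcal N'=\partial_\lambda\mathcal N=\sum_{i,l=1}^6\sum_{|\alpha|\le n-1}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha\partial_l\partial_ig}_\infty .
\]
Let $\lambda_0=c_0\sigma/n$, where $c_0$ is a small constant. The derivatives of order $i$ of $f_\rc^{in}$ are bounded by $C\varepsilon\sigma^{-3}(C/\sigma)^i(i!)^2$. Also $\sum_{|\alpha|=i}1/\alpha!=6^i/i!$, and $i!\le n^{i-1}$ for $1\le i\le n$. Hence $\mathcal N\le C_0\varepsilon\sigma^{-4}$ for $t=0$ and $\lambda=\lambda_0$. In the same way, \eqref{ext} gives for $\lambda\le\lambda_0$
\[
\sum_{1\le|\alpha|\le n}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha b_e}_\infty\lesssim\sigma^4\kappa\lambda,\qquad
\sum_{|\alpha|\le n}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha\nabla b_e}_\infty\lesssim\sigma^4\kappa .
\]
As long as $\supp g\subset\B$, Lemma~\ref{l:disp} gives
\[
\sum_{|\alpha|\le n}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha b_s}_\infty\lesssim\kappa\mathcal N,\qquad
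\sum_{|\alpha|\le n}\frac{\lambda^{|\alpha|}}{\alpha!}\norm{\partial^\alpha\nabla b_s}_\infty\lesssim\Big(\kappa+\frac\lambda n\Big)\mathcal N' .
\]
In the last sum we used $\norm{\partial^\alpha\nabla b_s}_\infty\lesssim\kappa\norm{\partial^\alpha\nabla^2g}_\infty$ when $|\alpha|<n$. When $|\alpha|=n$ we used instead $\norm{\partial^\alpha\nabla b_s}_\infty\lesssim\norm{\partial^\alpha\nabla g}_\infty$, and these top order terms of $\mathcal N$ add up to at most $\lambda\mathcal N'/n$.

The function $\partial^\alpha\partial_ig$ is transported by $b$, with the source
\[
-\sum_{0<\alpha'\le\alpha}\binom\alpha{\alpha'}\partial^{\alpha'}b\cdot\nabla\partial^{\alpha-\alpha'}\partial_ig
-\sum_{\alpha'\le\alpha}\binom\alpha{\alpha'}\partial^{\alpha'}\partial_ib\cdot\nabla\partial^{\alpha-\alpha'}g .
\]
Let $\lambda$ depend on time. Integrating along characteristics and summing over $\alpha$ and $i$, we obtain for almost every $t$
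\[
\frac{d\mathcal N}{dt}\le\Big[\dot\lambda+C\Big(\kappa+\frac\lambda n\Big)\mathcal N+C\sigma^4\kappa\lambda\Big]\mathcal N'+C\sigma^4\kappa\,\mathcal N .
\]
We choose $\lambda(0)=\lambda_0$ and
\[
\dot\lambda=-C_1\Big[\Big(\kappa+\frac{\lambda_0}n\Big)\varepsilon\sigma^{-4}+\sigma^4\kappa\lambda_0\Big].
\]
The constant $C_1$ is taken so large that the coefficient of $\mathcal N'$ is nonpositive whenever $\mathcal N\le3C_0\varepsilon\sigma^{-4}$. Since $\int_0^{2T}\kappa\,dt\lesssim\ell^2$, we have for $t\le2T$
\[
\frac{\lambda_0-\lambda(t)}{\lambda_0}\lesssim\frac{\ell^2\varepsilon n}{\sigma^5}+\frac{\varepsilon T}{n\sigma^4}+\sigma^4\ell^2=o(1),
\]
because $\varepsilon n$ and $\varepsilon T/n$ are both $O(1/k)$.

Consider an interval on which $\supp g\subset\B$ and $\mathcal N\le3C_0\varepsilon\sigma^{-4}$. On it, Gr\"onwall's lemma gives $\mathcal N\le2C_0\varepsilon\sigma^{-4}$. Hence
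\[
\norm{\nabla g}_\infty\lesssim\varepsilon\sigma^{-4},\qquad\norm{\nabla^2g}_\infty\lesssim\varepsilon\sigma^{-4}/\lambda_0\lesssim\sigma^{-5}/k .
\]
With Lemma~\ref{l:disp} and \eqref{ext}, this yields $|\nabla H^0|+|\nabla^2H^0|\lesssim\sigma^4\kappa$ on $\B$. The profile coordinates therefore move by $O(\sigma^4\ell^2)=o(\sigma)$. This gives the stated support, as well as
\[
\norm{g-f_\rc^{in}}_\infty\lesssim\sigma^4\ell^2\,\norm{\nabla f_\rc^{in}}_\infty\lesssim\varepsilon\ell^2 .
\]
Both assumptions on the interval have been strictly improved, so they hold on $[0,t_1]$. \qed

\begin{thebibliography}{99}
\bibitem{BD} C. Bardos and P. Degond, \emph{Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 101--118.
\bibitem{BW} J. Bedrossian and F. Wang, \emph{The linearized Vlasov and Vlasov--Fokker--Planck equations in a uniform magnetic field}, J. Stat. Phys. 178 (2020).
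\bibitem{BGIJ} I. Ben-Porat, A. Gagnebin, M. Iacobelli and J. Junn\'e, \emph{Propagation of velocity moments for the magnetized Vlasov--Poisson system with space-time dependent magnetic fields}, arXiv:2510.22753.
\bibitem{BG} D. Bohm and E. P. Gross, \emph{Theory of plasma oscillations. B. Excitation and damping of oscillations}, Phys. Rev. 75 (1949).
\bibitem{CDRW} F. Charles, B. Despr\'es, A. Rege and R. Weder, \emph{The magnetized Vlasov--Amp\`ere system and the Bernstein--Landau paradox}, J. Stat. Phys. 183 (2021).
\bibitem{CK} S.-H. Choi and S. Kwon, \emph{Modified scattering for the Vlasov--Poisson system}, Nonlinearity 29 (2016).
\bibitem{GS} Y. Guo and W. Strauss, \emph{Nonlinear instability of double-humped equilibria}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995).
\bibitem{Ha} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
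\bibitem{HH} D. Han-Kwan and M. Hauray, \emph{Stability issues in the quasineutral limit of the one-dimensional Vlasov--Poisson equation}, Comm. Math. Phys. 334 (2015).
\bibitem{HRV} H. J. Hwang, A. Rendall and J. J. L. Vel\'azquez, \emph{Optimal gradient estimates and asymptotic behaviour for the Vlasov--Poisson system with small initial data}, Arch. Ration. Mech. Anal. 200 (2011).
\bibitem{IRW} M. Iacobelli, S. Rossi and K. Widmayer, \emph{On the stability of vacuum in the screened Vlasov--Poisson equation}, J. Lond. Math. Soc. 113 (2026), e70426.
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov--Poisson system}, Int. Math. Res. Not. (2022).
\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991), 415--430.
\bibitem{Lo} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).
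\bibitem{Ni} L. Nirenberg, \emph{An abstract form of the nonlinear Cauchy--Kowalewski theorem}, J. Differential Geom. 6 (1972).
\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).
\bibitem{R1} A. Rege, \emph{The Vlasov--Poisson system with a uniform magnetic field: propagation of moments and regularity}, SIAM J. Math. Anal. 53 (2021).
\bibitem{R2} A. Rege, \emph{Propagation of velocity moments and uniqueness for the magnetized Vlasov--Poisson system}, Comm. Partial Differential Equations 48 (2023).
\bibitem{Sc} J. Schaeffer, \emph{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{Sm} J. Smulevici, \emph{Small data solutions of the Vlasov--Poisson system and the vector field method}, Ann. PDE 2 (2016).
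\bibitem{Wei} D. Wei, \emph{Nonlinear stability of the one dimensional screened Vlasov Poisson equation}, preprint, 2024.
\end{thebibliography}

\end{document}
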